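# Taut foliations with prescribed holonomy on closed three-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that an action on the line of the fundamental group of a closed, oriented, irreducible three-manifold is the holonomy of a taut foliation, provided some point has trivial stabilizer. The foliation is as smooth as the action, and it is transverse to one of finitely many flows which depend only on the manifold. This is a fibration theorem in which left orders take the place of cohomology classes. In particular, faithful representations into the universal cover of $PSL_2(\mathbb R)$ are holonomies of transversely projective foliations.

## 1. Introduction

Let $Y$ be a closed, connected, oriented, irreducible three-manifold with non-trivial fundamental group $G$ and universal cover $\widetilde Y$. The Heegaard diagram from which Ozsváth and Szabó [OS1] build the Floer homology of $Y$ also presents $G$, and one would like to know how the two are related. The L-space conjecture [BGW, J] places the answer in actions of $G$ on the line, with taut foliations as the intermediary. Our purpose is to convert a given action into a foliation without changing the action.

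By an *action* we mean an action of $G$ on $\mathbb R$ by orientation-preserving homeomorphisms. Every action admits equivariant maps $\widetilde Y\to\mathbb R$. If such a map is a submersion, its level sets descend to a co-oriented foliation of $Y$, and we call the action the *holonomy* of this foliation. A foliation is *taut* if every leaf meets a closed topological transversal.

**Theorem 1.1.** *Let $\rho$ be an action for which some point $x_0$ has trivial stabilizer. Then there are a smooth, nowhere zero vector field $X$ on $Y$ and a continuous $\rho$-equivariant map $\widetilde Y\to\mathbb R$ which is strictly increasing along the orbits of $X$. Its level sets descend to a taut foliation. If $\rho$ is of class $C^r$, with $1\le r\le\infty$, the map can be chosen to be a $C^r$ submersion.*

**Theorem 1.2.** *There are a finite set $B\subset G$ and vector fields $X_1,\dots,X_n$, depending only on $Y$, such that in Theorem 1.1 one may take $X=X_i$, where $i$ is determined by the order of the points $\rho(\gamma)x_0$ for $\gamma\in B$. The conclusion also holds, with the same $X_i$, for any action and point which order $B$ in the same way, whether or not that action is faithful.*

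For an action by translations, an equivariant submersion is a non-singular closed one-form. These exist only in fibered classes [St, Ti], which form finitely many cones, each with its own flow [Th, F]. When cohomology classes are replaced by orders, the finiteness survives and the obstruction disappears.

**Corollary 1.3.** *Every faithful real-analytic action is the holonomy of a $C^\infty$ taut foliation. In particular, every faithful representation $G\to\widetilde{PSL}_2(\mathbb R)$ is the holonomy of a transversely projective taut foliation.*

For example, this applies to any hyperbolic integer homology sphere whose discrete faithful representation has a Galois conjugate in $PSL_2(\mathbb R)$, since that conjugate is faithful and lifts.

**Corollary 1.4.** *For every action without a global fixed point, there are a co-oriented taut foliation of $Y$ and an equivariant map $\widetilde Y\to\mathbb R$ which is constant on leaves and non-decreasing along positive transversals. In particular, if such an action exists then $Y$ is not an L-space.*

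We do not prove the converse assertion of the L-space conjecture, that a manifold which is not an L-space has such an action.

Section 2 describes equivariant maps combinatorially. Section 3 introduces a weighted Thurston norm and studies the maps whose level surfaces minimize it. Section 4 shows that this property survives limits. In Section 5 we construct minimizers for every value of the weight. In Section 6 we let the weight tend to zero and prove the results above.

### 1.1. On the method

One would like to cancel the critical points of an equivariant map by compressing its level surfaces, as in Stallings' theorem. In general the line carries no invariant measure, so there is no total genus to decrease. We use continuation in place of minimization.

We ask each level surface to minimize $-\chi+\lambda w$, where $w$ is a combinatorial area. For large $\lambda$ there is an obvious solution. As $\lambda$ decreases, we meet walls at which the singular set breaks into two halves that must be moved apart. A half may be unable to move rigidly, because its fundamental group may fix its height but no nearby height. We therefore carry along a whole monotone path of solutions, running from one end of the line to the other. The path tells each half how to move, and we change only the order in which the two halves do so.

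### 1.2. Earlier work

Singular foliations were associated to left orders by Baik, Hensel and Wu [BHW] and by Zhao [Z]; see also Calegari [C]. Our solution for large $\lambda$ is of this kind. Li [Li], following work of S. Rasmussen, constructed taut foliations from left orders in Heegaard genus two. Zung [Zu] produced orders from monotone maps of leaf spaces to the line, which is the opposite direction to ours.

Our functional is a weighted form of Scharlemann's generalized Thurston norm [Sc]. The disk exchanges and size bounds come from the theory of least-weight normal surfaces [JO, Oe]. The proof of Proposition 4.1 adapts the general position argument of Roussarie and Thurston [R, Th] to laminations, as in [GO].

## 2. Topological preliminaries

Under our hypotheses $G$ is infinite, so $\widetilde Y$ is contractible. All surfaces below are two-sided.

### 2.1. Weights

Fix a simplicial triangulation $\mathcal T$ of $Y$ and a maximal tree $T_0$ in its one-skeleton. In each triangle choose a *center*, and join it to the three corners by *legs*. The edges and legs form a connected graph $\Gamma$ with vertex set $V$. Give each edge or leg $e$ a weight $w_e>0$ so that:

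- the weights are linearly independent over $\mathbb Q$;
- the three legs of a triangle satisfy the strict triangle inequalities;
- each edge of $\mathcal T$ outweighs all the legs together, and each edge of $T_0$ outweighs all of $\Gamma-T_0$.

For a compact surface $F$ transverse to $\Gamma$ and a parameter $\lambda>0$, put $n_e(F)=\#(F\cap e)$ and
$$\nu(F)=\big(-\chi(F),(n_e(F))_e\big),\qquad w(F)=\sum_e w_e\,n_e(F),\qquad c(F)=-\chi(F)+\lambda w(F).$$
We call $c$ the *cost*. Note that $w(F)$ determines every $n_e(F)$.

A normal arc is always drawn so that it crosses only the leg to the corner which it cuts off, and does so once. On normal surfaces, $\nu$ is then a linear function of the numbers of disks of each type.

### 2.2. States

**Definition 2.1.** A *state* for an action assigns to each tetrahedron $\tau$ of $\widetilde Y$ a finite tree $T_\tau$, a map from the corners of $\tau$ to $T_\tau$ whose image spans it, and a continuous, piecewise strictly monotone *height* $T_\tau\to\mathbb R$. Tetrahedra with a common triangle must induce the same subtree with the same heights. The assignment must be equivariant, and the heights must not all be equal.

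We send the center of a triangle to the median of its corners. The *nodes* of $T_\tau$ are the images of the vertices of $\widetilde\Gamma$, together with the remaining local extrema of the height, which we call *turning points*. Any other point separates the corners into two non-empty sets, and so determines a type of normal disk.

To realize a state geometrically, fix a countable dense invariant set $Z\subset\mathbb R$ containing the heights of the nodes. Map each edge of the triangulation of $\widetilde Y$ monotonically and equivariantly onto its arc in the tree. Do this so that the points with height in $Z$ are exactly those whose preimages are non-degenerate intervals, and so that these intervals are dense. Now fill in by normal arcs and disks.

The result is an equivariant map $f\colon\widetilde Y\to\mathbb R$, and we denote the state by the same letter. The set $f^{-1}(t)$ is a properly embedded normal surface if $t\notin Z$, and a three-manifold bounded by such surfaces if $t\in Z$. All these surfaces project to a nowhere dense lamination $\Lambda\subset Y$, co-oriented by increasing $f$.

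A state is determined by its height profiles along the edges of $\mathcal T$, up to reparametrization. We topologize states by the Fréchet distance between these profiles. Given a sequence with boundedly many nodes and bounded heights in each tetrahedron, we may pass to a subsequence with fixed combinatorial trees and convergent node heights. Its limit is obtained by collapsing the edges whose ends acquire the same height.

### 2.3. Gaps and cuts

A *gap* is the completion $W$ of a component of $Y-\Lambda$. Write $\partial W=R_+\sqcup R_-$, where $f$ increases as one leaves through $R_+$. The two-skeleton divides the gaps into *pieces*, indexed by points of the trees. There are three kinds:

- An *ordinary* piece comes from a point which is not a node. It is a product running from $R_-$ to $R_+$.
- A *fold* piece comes from a turning point. It is a product with both ends on $R_+$, or both on $R_-$.
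- A *principal* piece contains a point of $V$. Each tetrahedron contains at most six of these.

A *core* is a component of the union of the fold and principal pieces. Cores are compact. We shall use two conditions:

**(N)** In every gap, both $R_+$ and $R_-$ are non-empty.

**(N′)** No leaf of $\Lambda$ lifts to a compact surface in $\widetilde Y$.

Condition (N) implies (N′). Indeed, a compact leaf bounds a compact region in $\widetilde Y$, on which $f$ attains its maximum or minimum along a gap with one side empty. Under (N′) no leaf is a sphere. Moreover the gaps are irreducible, since a ball bounded by a sphere in a gap can contain no leaf.

A *cut* is a compact codimension zero submanifold $Q$ of the disjoint union of the gaps. Let $\partial_+Q=Q\cap R_+$, let $\partial_-Q$ be the closure of the rest of $\partial Q$, and put
$$S_Q=(R_+-\partial_+Q)\cup\partial_-Q,\qquad \nu(Q)=\nu(\partial_-Q)-\nu(\partial_+Q).$$
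Define $w(Q)$ and $c(Q)$ in the same way. We push $S_Q$ into the interior of the gaps. It separates $R_+$ from $R_-$, and has a single sheet in all but finitely many pieces. Conversely, any such surface comes from a cut, and we do not distinguish cuts with the same surface.

The *top set* of $Q$ is $V\cap Q$. An *interval* is a component $J$ of the intersection of an edge or leg with a gap, and we set
$$m_Q(J)=\#(S_Q\cap J)-\#(R_+\cap J).$$
A cut is *admissible* if $S_Q$ has no sphere components, and *normal* if $S_Q$ is normal. Irreducibility of the gaps gives the following observation.

**(∗)** Under (N′), a sphere component of $S_Q$ misses every arc from $R_-$ to $R_+$ which meets $S_Q$ exactly once.

**Lemma 2.2.** *Assume* (N′).

(a) *A regular neighborhood $Q_K$ of a core $K$ is an admissible cut, and $\sum_K\nu(Q_K)=0$.*

(b) *For any cut $Q$, the number $n_e(Q)$ is congruent modulo two to the number of endpoints of $e$ in the top set.*

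*Proof.* Admissibility follows from (∗). A segment between consecutive nodes of a tree has one upper and one lower end. It contributes one disk to $R_-$ and a normally parallel disk to $R_+$, and this accounts for all the disks bounding non-ordinary pieces. Linearity of $\nu$ now gives (a).

For (b), the parity of the number of crossings on an interval is determined by the sides on which its ends lie. An end on $\partial W$ lies on the same side for every cut. ∎

### 2.4. Normal cuts

**Lemma 2.3.** *Assume* (N′). *Any admissible cut can be turned into a normal admissible cut without increasing $-\chi$, $w$, or the number of points on edges of $\mathcal T$. If $w$ does not drop, the process does not alter the top set, the points on $\Gamma$, or the way in which arcs in the triangles pair off the points on edges.*

*Proof.* We use Haken's moves inside the gaps, discarding spheres as they appear.

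First compress inside the pieces, and discard closed components there, until the surface meets each piece in disks. Remove an innermost circle in a triangle by compressing along the disk which it bounds there. If a disk meets some edge twice, then two adjacent points of that edge lie on one disk, and an isotopy cancels them without creating crossings with legs. A compression followed by the removal of spheres never increases $-\chi$, and creates no crossings. Repetition leads to a union of normal disks.

Finally, straighten the arcs. An arc on the wrong side of the center crosses the other two legs, so by the triangle inequality straightening does not raise the weight. Every move which changes the points on $\Gamma$, or carries the surface across a point of $V$, lowers $w$. ∎

## 3. Minimal states

**Definition 3.1.** A state is *$\lambda$-minimal* if it satisfies (N) and $c(Q)\ge0$ for every admissible cut. An admissible cut with $c(Q)=0$ is *neutral*. For a given action, $\mathcal M_\lambda$ denotes the space of $\lambda$-minimal states.

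By Lemma 2.2, each $Q_K$ in a minimal state is neutral. Thus $R_+$ and $R_-$ have the same cost, and minimality is preserved when the line is reversed. The same lemma shows that (N′) and the inequality for cuts together imply (N), since a closed normal surface with no spheres has positive cost.

### 3.1. Neutral cuts

**Lemma 3.2.** *Consider $\lambda$-minimal states, for a fixed $\lambda$.*

(a) *If $Q\subset Q'$ are neutral cuts with the same top set, then $m_Q=m_{Q'}$ and $\nu(Q)=\nu(Q')$. In particular, a neutral cut with top set $\emptyset$ or $V$ has $\nu=0$.*

(b) *If neutral cuts with $\nu\neq0$ occur, there is a partition $V=I\sqcup\bar I$ into non-empty sets, depending only on $\lambda$, such that every such cut has top set $I$ or $\bar I$.*

(c) *A state has either one core, or two cores with vertex sets $I$ and $\bar I$. For all but countably many $\lambda$ it has one.*

*Proof.* (a) By Lemma 2.3, each of the two surfaces meets the boundary of each piece in normal curves of length three or four, together with circles missing $\Gamma$. We may span the normal curves by disjoint normal disks, and so assume that both cuts are normal.

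The region between the surfaces contains no point of $V$, so it is an interval bundle. A component with both ends on the same surface would be compact, and deleting its boundary would lower the cost. Hence the fibers match the crossings of $S_Q$ with those of $S_{Q'}$. The weights agree, so by neutrality the Euler characteristics agree too. For the last statement, compare with the empty cut, or with a large cut containing all the cores.

(b) The integer vectors $(a,(n_e))$ with $a+\lambda\sum w_en_e=0$ form a cyclic group, because $a$ determines $(n_e)$. Modulo two, therefore, the vector $(n_e(Q))$ of a neutral cut takes at most one non-zero value. Since $\Gamma$ is connected, Lemma 2.2(b) shows that this vector determines the top set up to complement. Now apply (a).

(c) A core made only of fold pieces would be an entire gap with one side empty. So every core contains a point of $V$, and we apply (a) and (b) to the cuts $Q_K$. The cyclic group in (b) is trivial for all but countably many $\lambda$. ∎

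### 3.2. Locality

Let $S$ be the surface of a normal cut. Consider the regions of edges, triangles and tetrahedra which lie between adjacent, normally parallel points, arcs or disks of $S$. Their union thickens to a compact interval bundle, the *parallelity bundle* (compare [La]). Its horizontal boundary lies in $S$, and its vertical boundary misses $\Gamma$.

A tetrahedron has at most six regions complementary to $S\cup\Lambda$ which are not products. Hence the total combinatorial length of the vertical boundary is at most a constant $C_0$, depending only on $\mathcal T$.

Call a normal cut *$R$-short* if it has at most $R$ sheets in each piece, and exactly one in each piece at distance more than $R$ from the cores.

**Lemma 3.3.** *Given $\lambda_0>0$, there is an $R$, independent of the action, with the following properties for all $\lambda\ge\lambda_0$.*

(a) *Under* (N′), *any admissible cut can be replaced by an $R$-short admissible cut of no greater cost.*

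(b) *In a minimal state, every normal neutral cut is $R$-short, and the tetrahedra of $Y$ contain at most $R$ nodes in all.*

*Proof.* Normalize the cut, and let $E$ be a component of its parallelity bundle. Replace $\partial_hE$ by $\partial_vE$, and discard spheres. If $\partial_vE$ is empty, this lowers the cost. Otherwise at most $C_0$ spheres appear, and the cost changes by at most
$$2+2C_0-\lambda w(\partial_hE).$$
Perform this move whenever it lowers the cost, and renormalize. The number of points on edges drops each time, so the process ends.

At that point the bundle has at most $C_0$ components, each of bounded weight and each adjacent to a principal piece. This proves (a) and the first part of (b). Every fold piece belongs to the parallelity bundle of one of the neutral normal surfaces $R_\pm$, which proves the rest. ∎

A gap violating (N) is a core. Together with (∗), the lemma therefore has two consequences.

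**(L)** Whether a state is minimal, and which normal cuts are neutral, can be read off from the $R$-neighborhood of its cores in their gaps, one component at a time.

**(F)** For $\lambda\geq\lambda_0$, only finitely many vectors $\nu(Q)$ need to be tested in deciding whether a state with boundedly many nodes is minimal.

In particular, the choice of $Z$ is immaterial. Note also that each node of a minimal state has the height of a vertex of $\widetilde\Gamma$ within bounded distance. So only finitely many minimal states have given vertex heights.

### 3.3. Disks

A compact surface $F$ is *vertical* if it meets some fibered neighborhood $N$ of $\Lambda$ in a union of fibers. Here we require that the horizontal boundary of $N$ lie in $\Lambda$, that $f$ be monotone on fibers, and that $\Gamma\cap N$ be a union of fibers. Since $\Lambda$ is nowhere dense, any surface can be made vertical by a small isotopy preserving its crossings with $\Gamma$; see [GO]. The closed curves of $F\cap\Lambda$ then form finitely many compact families of parallel circles.

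Within such a family, *bounding a disk of a given weight in the leaf is an open and closed condition*. Indeed, a disk of bounded weight and bounded boundary length meets boundedly many normal disks. Moreover, level surfaces converging to a leaf from one side are eventually normally isotopic to it on any compact subset of $\widetilde Y$, since only finitely many nodes are involved.

**Lemma 3.4.** *In a minimal state, let $D\subset Y$ be an embedded disk with $c(D)\le0$ whose boundary lies in a leaf. Then $\partial D$ bounds a disk $D'$ in that leaf with $w(D')\le w(D)$.*

*Proof.* Make $D$ vertical. It lifts to $\widetilde Y$, where level surfaces are closed sets, so $D\cap\Lambda$ consists of circles. Call such a circle $\gamma$ *good* if it bounds a disk in its leaf whose weight is at most that of the subdisk $D_\gamma\subset D$.

Goodness is open and closed. So if some circle is bad, there is an innermost bad circle $\gamma$, and it is isolated from the inside. It is the outer boundary of a planar surface in a gap $W$, all of whose inner boundary circles are good.

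If the leaf disk of an inner circle contained $\gamma$, then $\gamma$ would be good. So these leaf disks miss $\gamma$, and they are disjoint or nested. Cap off the planar surface with them, pushing the innermost ones deepest into $W$. We obtain an embedded disk $D^*\subset W$ with boundary $\gamma$ and $w(D^*)\le w(D_\gamma)$. By symmetry, assume $\gamma\subset R_+$.

A regular neighborhood $Q$ of $D^*$ is a cut with empty top set, with $\nu(Q)\ne0$, and with cost $2c(D^*)\le0$. By Lemma 3.2(a) it is not admissible. Discard the sphere in $S_Q$.

If this sphere arose by compressing a torus of $R_+$, the resulting cut would have negative cost. Hence $\gamma$ bounds a disk $D'\subset R_+$, and the resulting cut has cost $c(D^*)-c(D')\ge0$. So $\gamma$ is good, a contradiction. ∎

## 4. Limits of minimal states

### 4.1. Collapsing

Suppose that $p\colon\mathbb R^*\to\mathbb R$ is a continuous, non-decreasing surjection of lines which is equivariant for two actions. A state $f^*$ for the first action *collapses* to the state $f=p\circ f^*$, provided the latter is non-constant. Each gap of $f$ is a union of leaves and gaps of $f^*$.

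**Proposition 4.1.** *If $f^*$ is $\lambda$-minimal, so is $f$. Moreover, for each neutral cut $Q$ of $f$ with $\nu(Q)\ne0$, there is a neutral cut $Q^*$ of $f^*$ with the same $\nu$ and the same top set, such that*
$$m_Q(J)=\sum_{J^*\subset J}m_{Q^*}(J^*)$$
*for every interval $J$.*

*Proof.* The state $f$ inherits (N′). Let $Q$ be an admissible cut of $f$. We may assume that it misses $R_-$.

Enlarge $Q$ by a thin collar of part of $R_+$, as follows. Arrange that $\partial_+Q$ contains each compact component of $R_+$ which it meets. Arrange also that it meets every other component either not at all, or in a connected surface of weight greater than $1/\lambda$ with no complementary disks. Make $F=\partial_-Q$ vertical with respect to the lamination $\Lambda^*$ of $f^*$.

Call a circle of $F\cap\Lambda^*$ *small* if it bounds a disk of cost at most zero in its leaf. By construction, no component of $\partial F$ is small.

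*Step 1: removing small circles.* Consider the small circles whose leaf disks have interior disjoint from $F$. They form an open and closed set. Cover this set by finitely many disjoint thin annuli in $F$, each with boundary in gaps of $f^*$. Replace each annulus in turn by two parallel copies of the leaf disk $D'$, lying in those gaps, and discard any sphere so created. There are three possibilities.

1. No sphere appears, and the cost changes by $2c(D')\le0$.
2. A disk $D\subset F$ is exchanged for $D'$. The cost changes by $c(D')-c(D)$, which is at most zero by Lemma 3.4.
3. A torus is deleted, and the cost does not rise.

No new intersections with $\Lambda^*$ are created, and the depth to which small circles are nested in the leaves decreases. After finitely many rounds there are no small circles. By Lemma 3.4, no circle of $F\cap\Lambda^*$ then bounds a disk of cost at most zero in $F$, either.

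*Step 2: counting.* Let $N$ be a fibered neighborhood of $\Lambda^*$ for which $F$ is vertical. Let $M$ be the closure of its complement, and put $Q^*=Q\cap M$. This is a cut of $f^*$ with the same top set as $Q$.

The first coordinate of $\nu(Q)$ is $-2\chi(Q,\partial_+Q)$. The set $Q-\partial_+Q$ is the disjoint union of $Q^*-\partial_+Q^*$ and a family of segments of fibers of $N$, each closed below and open above. This family has compactly supported Euler characteristic zero, so
$$\chi(Q,\partial_+Q)=\chi(Q^*,\partial_+Q^*).$$
The same segments along $\Gamma$ give the stated formula for $m$. Hence $\nu(Q^*)=\nu(Q)$.

*Step 3: spheres.* By (∗), a sphere in $S_{Q^*}$ avoids the vertical boundary of $M$. It is therefore made of subsurfaces of $F$ and of leaves, joined along circles of $F\cap\Lambda^*$. At least two of these subsurfaces are disks. By Step 1 the disks have positive cost, and the other subsurfaces have non-negative cost.

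So discarding spheres from $S_{Q^*}$ lowers its cost, and minimality of $f^*$ gives $c(Q^*)\ge0$. This proves that $f$ is minimal.

*Step 4: equality.* Suppose that the original cut is neutral, with $\nu\ne0$. Then every move in Step 1 preserves the cost, and $Q^*$ is admissible and neutral. It remains to see that Step 1 changes neither $m_Q$ nor the top set.

A closed component of $F$ which bounds in its gap must be a torus missing $\Gamma$, and we delete such components at the outset. This excludes the third kind of move. Lemma 3.2(a) excludes the first.

In the second, $w(D)=w(D')$, and the cut changes by a ball bounded by $D\cup D'$. The interior of this ball misses $F$, so the ball lies on one side of $F$. By Lemma 2.2(b) it contains none of $V$ or all of $V$. The latter is impossible, since both sides of $F$ contain points of $V$. Thus the old and new cuts are nested and have the same top set, and Lemma 3.2(a) applies. ∎

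### 4.2. Consequences

**Proposition 4.2.** *A non-constant limit $f$ of $\lambda$-minimal states $f_n$ is $\lambda$-minimal. If $f$ has a neutral cut with $\nu\ne0$, then for large $n$ the state $f_n$ has a neutral cut with the same $\nu$ and the same top set.*

*Proof.* It suffices to treat a subsequence with fixed trees and convergent node heights. Replace each point $t$ in the finitely many orbits of the limiting heights by an interval $\{t\}\times[-\infty,\infty]$, and let $\gamma(t,s)=(\gamma t,\gamma s)$.

If a node of $f_n$ has height $s_n\to t$, give it the new height $(t,s_n)$. For large $n$ this defines a state $f_n^*$ which collapses to $f$. The $R$-neighborhoods of its cores agree with those of $f_n$, because they depend on only finitely many comparisons of heights, up to the action of $G$. Apply (L) and Proposition 4.1. ∎

A normal neutral cut $Q$ of $f$ allows us to *split* $f$. Blow up the orbits of the relevant heights to intervals on which the stabilizers act trivially, and place the part of each gap on the $R_+$ side of $S_Q$ above the rest.

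The split state has $S_Q$ among its leaves, and it is minimal. Indeed, a cut of its upper gaps is a cut of $f$, and so is the union of $Q$ with a cut of its lower gaps. Condition (N) holds because no closed part of $S_Q$ can be deleted.

**Proposition 4.3.** *Let $Q$ be a normal neutral cut with top set $I$. Every normal neutral cut of the same state with top set $I$ is normally isotopic to $Q$. Every neutral cut with top set $\bar I$ has $\nu=-\nu(Q)$.*

*Proof.* Split along $Q$, and transfer the second cut to the split state by Proposition 4.1. Its restrictions to the upper and lower gaps are neutral, and each contains all or none of the vertices there. Lemma 3.2(a) therefore determines $m$ and $\nu$ for both restrictions. This gives both claims, since a normal cut is determined by $m$. ∎

## 5. Existence of minimal states

Fix an action without a global fixed point, and a set $V_0$ of lifts of the points of $V$.

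**Lemma 5.1.** *Along a sequence in $\mathcal M_\lambda$, if the height of one vertex in $V_0$ stays bounded, then so do the heights of all of them.*

*Proof.* Regard $\mathbb R$ as an open interval in a larger line, on whose complement $G$ acts trivially. If the lemma fails, a subsequence converges to a non-constant state with a vertex at height $\pm\infty$. The gap containing that vertex has one side empty. This contradicts Proposition 4.2. ∎

**Definition 5.2.** A *sweep* is a continuous path $r\mapsto f_r$ from $\mathbb R$ to $\mathcal M_\lambda$ such that each vertex height $f_r(v)$ is non-decreasing and $\sum_{v\in V_0}f_r(v)=r$.

By Lemma 5.1, each vertex height takes every real value along a sweep.

The sweeps form a compact space for locally uniform convergence. For bounded $r$, the states $f_r$ lie in a compact set. If equicontinuity failed, we would find paths of definite diameter along which the vertex heights vary arbitrarily little. In the limit these would give infinitely many minimal states with the same vertex heights, which is impossible.

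**Theorem 5.3.** *For every $\lambda>0$ there is a sweep in $\mathcal M_\lambda$.*

The proof occupies the rest of this section.

### 5.1. Large weight

Fix a lift $\widetilde T_0$ of $T_0$. For $x\in\mathbb R$, give $\gamma\widetilde T_0$ the height $\gamma x$, and let each $T_\tau$ be the interval spanned by the heights of the corners. This state has no turning points and a single core. It satisfies (N), since some generator of $G$ moves $x$.

Let $Q$ be a normal cut. The height is monotone along each edge or leg $e$, so $n_e(Q)\geq-1$. If the top set separates the vertices of $\mathcal T$, then $S_Q$ crosses an edge of $T_0$, and $w(Q)>0$ by the choice of weights.

Otherwise $n_e(Q)\ge0$ on all edges of $\mathcal T$. If equality always holds, then $S_Q$ is normally isotopic to $R_+$ or $R_-$, and $\nu(Q)=0$. If not, we again have $w(Q)>0$.

By (F), all these states are minimal once $\lambda$ is large enough. As $x$ varies they form a sweep, after reparametrization.

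### 5.2. Walls

By Lemma 3.3 and (F), there are finitely many *walls* in $[\lambda_0,\infty)$ such that $\mathcal M_\lambda$ is constant on each complementary interval, and can only grow at its endpoints. So it suffices to start with a sweep at a wall $\lambda$, and to find one for slightly smaller parameters.

A state in $\mathcal M_\lambda$ stays minimal when $\lambda$ decreases slightly, unless it has a neutral cut of positive weight. Let $U$ be the set of states having such a cut with top set $I$, and let $\bar U$ be the corresponding set for $\bar I$. These sets are open by Proposition 4.2 and disjoint by Proposition 4.3. We seek a sweep avoiding both.

Call a vertex of $\widetilde\Gamma$ *upper* or *lower* according as it lies over $I$ or $\bar I$. Fix $d$ large compared with $R$ and with the size of all cores and short cuts. A *coincidence* of $f$ is a pair of vertices at distance at most $d$ with the same height. It is *mixed* if it consists of an upper vertex $u$ and a lower vertex $u'$.

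Up to the action of $G$, there are only finitely many pairs of vertices at distance at most $d$. So if $g$ is near $f$, every coincidence of $g$ is a coincidence of $f$. We say that $g$ is

- a *translate* of $f$ if it has all the coincidences of $f$;
- *separated* if $g(u)>g(u')$ for every mixed coincidence $(u,u')$ of $f$.

The trees of $f$ are obtained from those of $g$ by collapsing short subtrees. For a translate nothing is collapsed, and the $R$-neighborhoods of the cores are the same as for $f$.

We shall also use the following remark. The points of $I$ always lie in one core, so their heights are tied together by coincidences. Hence if $g$ is near $f$ and one upper vertex has the same height in $g$ as in $f$, then all upper vertices do. The same holds with $f$ replaced by a translate, and for lower vertices.

**Lemma 5.4.** *Let $g\in\mathcal M_\lambda$ be sufficiently near $f\in\mathcal M_\lambda$, and separated. Then $g$ has two cores, and $f$ has a normal neutral cut with top set $I$ whose vector $\nu$ is that of the upper core of $g$.*

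*Proof.* A core of $g$ containing both kinds of vertices would give a mixed coincidence of $g$, and hence of $f$. So there are two cores, and each node of $g$ is upper or lower.

In each tetrahedron, consider the nodes of $g$ whose heights collapse to a given height of $f$. The upper ones lie above the lower ones, and we choose a *threshold* level between them. The disks of $g$ at the threshold levels match across triangles. Together with single sheets in the remaining pieces, they form a normal cut of $f$ with top set $I$. Counting disks as in Lemma 2.2 shows that its vector $\nu$ is that of the upper core.

By (∗), a sphere in this cut would have bounded size. It could then be placed at a single level of $g$, and would be a leaf of $g$. So the cut is admissible, and hence neutral. ∎

**Lemma 5.5.** *Let $f\in U$. Let $g,g'\in\mathcal M_\lambda$ be sufficiently near $f$, each either separated or a translate. Suppose that $g(u)>g'(u')$ for every mixed coincidence of $f$. Then there is a state $g\#g'\in U$ with the upper heights of $g$ and the lower heights of $g'$, depending continuously on $(g,g')$.*

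*Proof.* Let $Q$ be the normal neutral cut of $f$ with top set $I$. By Lemma 5.4 and Proposition 4.3, the thresholds of a separated state reproduce $Q$. A translate inherits $Q$ itself, and in its trees we insert an edge of length zero for each disk of $S_Q$.

Sever the trees of $g$ and $g'$ at the thresholds and at the middles of their long edges. In both cases the fragments correspond to the regions on the two sides of $S_Q$, and they are joined in the same pattern.

Take the upper fragments from $g$ and the lower fragments from $g'$, and rejoin them by monotone edges. By hypothesis, each edge through a threshold still rises from its lower fragment to its upper one. The construction is equivariant and commutes with restriction to triangles, so it defines a state $g\#g'$. Its profiles along the edges of $\mathcal T$ vary continuously.

Within distance $R$ of the upper core, the level of that core lies above every lower node with nearly the same height. So its $R$-neighborhood is the same as in $g$, or as in $g$ split along $Q$. The same holds for the lower core and $g'$. By (L), the new state is minimal. Its upper core has vector $\nu(Q)$, so it lies in $U$. ∎

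### 5.3. Reordering a sweep

For a sweep, let $x(r)$ be the sum of the heights of the upper vertices in $V_0$, and let $y(r)=r-x(r)$. Both functions are non-decreasing. Put
$$\Phi=\int_{\mathbb R}e^{-|r|}x(r)\,dr.$$
This is a continuous function on the space of sweeps.

**Lemma 5.6.** *A sweep which meets $U$ can be changed so as to increase $\Phi$, using only new states which lie in $U$.*

*Proof.* Let $J$ be a component of $\{r: f_r\in U\}$. Say that the sweep is *ordered* on an interval if $y$ is constant on an initial part of it and $x$ is constant on the rest. Either part may be empty. Let $C\subset J$ be the relatively closed set of parameters having no neighborhood on which the sweep is ordered. The sweep is ordered on each component of $J-C$.

*The set $C$ is non-empty.* Otherwise the sweep is ordered on $J$. By Lemma 5.1, neither $x$ nor $y$ is constant on a half-line. So $J$ has a finite endpoint $a$ of one of two kinds: a left endpoint with $y$ constant just to its right, or a right endpoint with $x$ constant just to its left.

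In either case, $f_r$ is separated relative to $f_a$ for $r\in J$ near $a$. By Proposition 4.3, the upper core of $f_r$ has positive weight. Lemma 5.4 then gives $f_a\in U$, a contradiction.

*Choice of an interval.* Choose $r_0\in C$ so that $f=f_{r_0}$ has as few orbits of coincidences as possible. Then $f_r$ is a translate of $f$ for all $r\in C$ near $r_0$.

If $r_0$ is not isolated in $C$, choose $a<b$ in $C$, close to $r_0$, with a point of $C$ strictly between them. If $r_0$ is isolated, then $x$ is constant just to its left and $y$ is constant just to its right, and we choose $a<r_0<b$ close to it. In both cases the sweep is not ordered on $[a,b]$.

For each $r\in[a,b]-C$ there is a nearby $\bar r\in C$ such that either
$$x(r)>x(\bar r),\ \ y(r)=y(\bar r),\qquad\text{or}\qquad x(r)=x(\bar r),\ \ y(r)<y(\bar r).$$
Since $f_{\bar r}$ is a translate, it follows that $f_r$ is separated.

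*The change.* For $a\le r''\le r'\le b$, every mixed coincidence of $f$ satisfies
$$f_{r'}(u)\ge f_{r'}(u')\ge f_{r''}(u').$$
If the outer inequality is always strict, Lemma 5.5 defines $f_{r'}\#f_{r''}$. Otherwise $f_{r'}$ is a translate with the same lower heights as $f_{r''}$. In that case the same construction, with edges of length zero, gives $f_{r'}\#f_{r''}=f_{r'}$.

Replace the sweep on $[a,b]$ by the path $r\mapsto f_r\#f_a$, followed by the path $r\mapsto f_b\#f_r$, and reparametrize. The new function $x$ on this interval is
$$\min\{x(a)+r-a,\ x(b)\}.$$
This is at least the old function, and is somewhere larger. ∎

**Proof of Theorem 5.3.** At a wall, take a sweep minimizing $\Phi$. By Lemma 5.6, with $I$ and $\bar I$ interchanged, it avoids $\bar U$.

Since $\bar U$ is open, the sweeps avoiding it form a non-empty compact set. Among them, take one maximizing $\Phi$. Since $U$ and $\bar U$ are disjoint, Lemma 5.6 shows that this sweep avoids $U$ as well. It is therefore a sweep for slightly smaller $\lambda$.

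Starting from Subsection 5.1 and crossing finitely many walls, we reach any given $\lambda_0>0$. ∎

## 6. Conclusion: the foliation

### 6.1. A uniform bound

**Lemma 6.1.** *The number of nodes of a $\lambda$-minimal state is bounded independently of $\lambda>0$.*

*Proof.* Let $E$ be a component of the parallelity bundle of $R_+$; the case of $R_-$ is symmetric. The curves of $\partial(\partial_hE)$ have length at most $C_0$. Up to isotopy preserving $\Gamma$, there are only finitely many such curves. For each one which bounds an embedded disk in $Y$, fix such a disk, and let $C_1\geq 1$ bound their weights. By Lemma 3.3, we may assume that $\lambda\le1/C_1$.

Replace $\partial_hE$ by $\partial_vE$, and discard the $s$ spheres which appear. The weight drops, so minimality forces
$$\chi(\partial_hE)+2s>0.$$
Each of these spheres contains at least two disk components of $R_+-\partial_hE$. The union of $\partial_hE$ with all such disks therefore has positive Euler characteristic, and so has a disk component.

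By Lemma 3.4 this disk has weight at most $C_1$. It contains a component of $\partial_hE$, so $w(\partial_hE)\le2C_1$. There are at most $C_0$ components $E$, and the lemma follows. ∎

**Proposition 6.2.** *For an action without a global fixed point, and any $x_0\in\mathbb R$, there is a state with a single core, whose lifts have heights in the orbit of $x_0$, which is $\lambda$-minimal for a sequence $\lambda\to0$.*

*Proof.* Take a sequence $\lambda\to0$ avoiding the countably many exceptional values in Lemma 3.2(c). For each term, Theorem 5.3 gives a minimal state with one core in which a chosen vertex has height $x_0$.

By Lemma 6.1 these cores have bounded size. So the node heights in each tetrahedron lie in a fixed finite subset of $Gx_0$. Only finitely many such states exist, and one of them occurs infinitely often. ∎

### 6.2. Proofs of the main results

**Proof of Theorem 1.1.** After restricting to an invariant open interval containing $x_0$, we may assume that there is no global fixed point. Let $f$ be the state given by Proposition 6.2, and let $W$ be the gap containing its core. Since $x_0$ has trivial stabilizer, $W$ lifts homeomorphically to $\widetilde Y$.

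*The level surfaces are unions of planes.* The gaps of the lifted lamination are copies of $W$ and products made of ordinary pieces. All of them satisfy the inequality for cuts. For the products, this holds because a normal cut there is a union of parallel sheets.

Any given disk has negative cost for small $\lambda$. The proof of Lemma 3.4 therefore applies in $\widetilde Y$, and shows that every level surface is incompressible. By the loop theorem its components are simply connected, and by (N′) they are planes.

*The gap $W$ is a product.* Let $P$ be the union of a regular neighborhood of the core with the compact components of its complement in $W$. The rest of $W$ is an interval bundle with no compact components.

Each boundary circle of $P\cap R_\pm$ bounds a disk in a plane of $R_\pm$. That disk contains no component of $R_\pm-P$, so it is a component of $P\cap R_\pm$. Thus a vertical annulus of $P$ and two disks form a sphere in $\partial P$. By irreducibility, $P\cong D^2\times[0,1]$, with its ends on $R_-$ and $R_+$.

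*The submersion.* The complement of $P$ is fibered by arcs transverse to $\Lambda$. These arcs and the segments of $D^2\times[0,1]$ join to form the orbits of a nowhere zero vector field $X$, which we may take to be smooth. The function $f$ is non-decreasing along orbits, and every orbit leaves each gap in finite time.

We may therefore cover $Y$ by finitely many embedded flow boxes $D\times[0,1]$ on whose lifts $f(z,1)>f(z,0)$. In a lift of each box in turn, replace $f(z,t)$ by
$$(1-\psi(z))\,f(z,t)+\psi(z)\big((1-t)f(z,0)+tf(z,1)\big),$$
where $\psi$ is a bump function, positive on the interior of $D$. Extend equivariantly. The result is strictly increasing along orbits, so its level sets form a foliation.

If $\rho$ is $C^r$ with $r\geq1$, the slope along orbits is locally bounded below by a positive constant. Mollify successively in flow boxes, patching with bump functions. A sufficiently fine mollification keeps the slope positive, and we obtain a $C^r$ submersion.

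*Tautness.* A co-oriented $C^0$ foliation is taut if it has no dead end, that is, no compact region bounded by leaves all co-oriented inwards [KR2]. The modifications above only slide level surfaces along orbits. So a dead end would give a region bounded by leaves of $\Lambda$, all co-oriented inwards.

The single core lies either in this region or in its complement. On the side without the core, the height is monotone along every segment of an edge of $\mathcal T$. Such a segment would cross the boundary inwards at one end and outwards at the other, which is impossible. ∎

**Proof of Theorem 1.2.** In the construction above, mark the finitely many points of the trees, up to $G$, which are nodes or which index pieces of $P$. Their heights have the form $\rho(\gamma)x_0$. The combinatorics of the marked trees, and their matching across triangles, depend only on the order of these points for $\gamma$ in some finite set.

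Suppose that another action and point order this finite set in the same way. Relabel the marked points, and extend monotonically. We obtain a state with the same single core and the same ball $P$, whose lamination is carried by the same fibered complement. The last two steps of the previous proof apply to it, with the same vector field $X$.

A pair $(\rho,x_0)$ as in Theorem 1.1 determines a left order on $G$, and every left order arises in this way. The orders which agree with a given one on a finite set form a neighborhood of it in the space of left orders. This space is compact [Si], so finitely many of the neighborhoods just described cover it. Let $B$ be the union of the corresponding finite sets. ∎

**Proof of Corollary 1.3.** In a faithful analytic action, each non-trivial element has only countably many fixed points. So some point has trivial stabilizer, and Theorem 1.1 applies. ∎

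**Proof of Corollary 1.4.** Boyer, Rolfsen and Wiest [BRW, Theorem 1.1] proved that $G$ is left-orderable as soon as it has a non-trivial homomorphism to a left-orderable group. This applies here, since the group of orientation-preserving homeomorphisms of the line is left-orderable.

Blow up one orbit of the given action to a family of intervals, and let the stabilizer act on its interval with a free orbit. Apply Theorem 1.1 to the new action, and compose with the map which collapses the intervals.

Finally, an L-space admits no co-oriented taut $C^0$ foliation, by Ozsváth and Szabó [OS2], Bowden [Bo], and Kazez and Roberts [KR1]. ∎

### 6.3. Further remarks

The hypothesis on $x_0$ cannot simply be dropped from Theorem 1.1, as the action by translations associated to a non-fibered class shows. Proposition 6.2 is what remains true in general. All the singularities can be gathered into one gap whose boundary minimizes $-\chi$, and whose fundamental group maps into the stabilizer of a prescribed point.

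Each $X_i$ defines a $\mathrm{Spin}^c$ structure, in the sense used in [OS1]. So Theorem 1.2 assigns $\mathrm{Spin}^c$ structures to left orders in a locally constant way. We have not shown that this assignment is independent of our choices.

## References

- [BHW] H. Baik, S. Hensel and C. Wu, *Foliations from left orders*, arXiv:2108.09694.
- [Bo] J. Bowden, *Approximating $C^0$-foliations by contact structures*, Geom. Funct. Anal. 26 (2016).
- [BGW] S. Boyer, C. Gordon and L. Watson, *On L-spaces and left-orderable fundamental groups*, Math. Ann. 356 (2013).
- [BRW] S. Boyer, D. Rolfsen and B. Wiest, *Orderable 3-manifold groups*, Ann. Inst. Fourier 55 (2005).
- [C] D. Calegari, *Foliations transverse to triangulations of 3-manifolds*, Comm. Anal. Geom. 8 (2000).
- [F] D. Fried, *Fibrations over $S^1$ with pseudo-Anosov monodromy*, Astérisque 66–67 (1979).
- [GO] D. Gabai and U. Oertel, *Essential laminations in 3-manifolds*, Ann. of Math. 130 (1989).
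- [JO] W. Jaco and U. Oertel, *An algorithm to decide if a 3-manifold is a Haken manifold*, Topology 23 (1984).
- [J] A. Juhász, *A survey of Heegaard Floer homology*, in New Ideas in Low Dimensional Topology, World Scientific, 2015.
- [KR1] W. Kazez and R. Roberts, *$C^{1,0}$ foliation theory*, Algebr. Geom. Topol. 19 (2019).
- [KR2] W. Kazez and R. Roberts, *Taut foliations*, arXiv:1605.02007.
- [La] M. Lackenby, *The crossing number of composite knots*, J. Topol. 2 (2009).
- [Li] T. Li, *Taut foliations of 3-manifolds with Heegaard genus two*, arXiv:2202.00737.
- [Oe] U. Oertel, *Homology branched surfaces: Thurston's norm on $H_2(M^3)$*, London Math. Soc. Lecture Note Ser. 112 (1986).
- [OS1] P. Ozsváth and Z. Szabó, *Holomorphic disks and topological invariants for closed three-manifolds*, Ann. of Math. 159 (2004).
- [OS2] P. Ozsváth and Z. Szabó, *Holomorphic disks and genus bounds*, Geom. Topol. 8 (2004).
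- [R] R. Roussarie, *Plongements dans les variétés feuilletées et classification de feuilletages sans holonomie*, Publ. Math. IHÉS 43 (1974).
- [Sc] M. Scharlemann, *Sutured manifolds and generalized Thurston norms*, J. Differential Geom. 29 (1989).
- [Si] A. Sikora, *Topology on the spaces of orderings of groups*, Bull. London Math. Soc. 36 (2004).
- [St] J. Stallings, *On fibering certain 3-manifolds*, in Topology of 3-Manifolds and Related Topics, Prentice-Hall, 1962.
- [Th] W. Thurston, *A norm for the homology of 3-manifolds*, Mem. Amer. Math. Soc. 339 (1986).
- [Ti] D. Tischler, *On fibering certain foliated manifolds over $S^1$*, Topology 9 (1970).
- [Z] B. Zhao, *Left orderability, foliations, and transverse $(\pi_1,\mathbb R)$ structures for 3-manifolds with sphere boundary*, arXiv:2107.09272.
- [Zu] J. Zung, *Taut foliations, left-orders, and pseudo-Anosov mapping tori*, arXiv:2006.07706.
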